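\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\Z{\mathbf{Z}}
\def\Q{\mathbf{Q}}
\def\F{\mathbf{F}}
\def\N{\mathbf{N}}
\def\O{\mathcal{O}}
\def\W{\mathcal{W}}
\def\cE{\mathcal{E}}
\def\cH{\mathcal{H}}
\def\cL{\mathcal{L}}
\def\cZ{\mathcal{Z}}
\def\q{\mathfrak{q}}
\def\rad{\mathfrak{r}}
\def\bb{\mathbf{b}}
\def\bm{\mathbf{m}}
\def\bn{\mathbf{n}}
\def\one{\mathbf{1}}
\def\e{\varepsilon}
\def\ld{\langle}
\def\rd{\rangle}
\def\Nt{\tilde{N}}
\def\Sel{\mathrm{Sel}}
\def\Sol{\mathrm{Sol}}
\def\Herm{\mathrm{Herm}}
\def\Hom{\mathrm{Hom}}
\def\End{\mathrm{End}}
\def\Aut{\mathrm{Aut}}
\def\Gal{\mathrm{Gal}}
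\def\GL{\mathrm{GL}}
\def\Sp{\mathrm{Sp}}
\def\loc{\mathrm{loc}}
\def\mat#1#2#3#4{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title[A mass formula for Selmer ranks of quadratic twists]{A mass formula for Selmer ranks of quadratic twists of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Klagsbrun, Mazur and Rubin gave a formula for the proportion of quadratic twists of an elliptic curve that have even $2$-Selmer rank. Ordering twists by conductor, we give a formula for the whole distribution of the $2$-Selmer rank, valid for every abelian variety $A$ over every number field. It is a sum over the projective modules of a finite ring with involution determined by $A[4]$. We evaluate it for the elliptic curves without rational $2$-torsion that earlier methods exclude, and find a new family of distributions. We also compute the disparity of a generic $(1,2)$-polarized abelian surface, where the parity of the Selmer rank is not determined locally.
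\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

The statistics of $2$-Selmer groups in families of quadratic twists have been studied intensively since Heath-Brown's work \cite{hb} on the congruent number curves. Let $A$ be an abelian variety over a number field $K$, and for a quadratic character $\chi$ of $G_K$ put
$$
s(\chi) := \dim_{\F_2}\Sel_2(A^\chi/K).
$$
The mean value of $(-1)^{s(\chi)}$ is the {\em disparity} $\delta(A/K)$. For an arbitrary elliptic curve, Klagsbrun, Mazur and Rubin \cite[Theorem A]{kmr} showed that it is, up to sign, a finite product of local factors. Yu \cite{yu} and then Morgan \cite{morgan} computed it for odd degree hyperelliptic Jacobians and for all principally polarized abelian varieties. These results rest on the self-duality of $A[2]$, and they see only the parity of $s(\chi)$.

In this paper we compute the entire distribution of $s(\chi)$, with no hypothesis on $A$ or $K$. Densities and means are taken with characters ordered by the norm of the conductor. Isogenies can force $s(\chi)$ to be large \cite{klo}, so following Smith \cite{sm2} we put
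$$
\tau(\chi) := \max_T \sum_\q \bigl(\dim (A/T)(K_\q)[2] - \dim A(K_\q)[2]\bigr).
$$
Here $T$ runs over the Galois submodules of $A[2]$, and $\q$ over the primes where $\chi$ ramifies that lie outside a fixed finite set $\Sigma$. Our main result (see Theorem \ref{main}) is the following.

\begin{introthm}
\label{thma}
Let $A$ be an abelian variety over a number field $K$. Apart from a set of density zero, the quadratic characters of $G_K$ fall into finitely many classes of explicit positive density, on each of which $\tau(\chi)$ has constant parity. To each class are attached an integer $e$ and a finite ring with involution $R$, and the proportion of $\chi$ in the class with $s(\chi) = \tau(\chi)+e+r$ is
$$
\mu(r) = \kappa \sum_P \frac{|\End_R(P)|}{|\Aut_R(P)|}\,\theta(P,r).
$$
The sum is over the projective $R$-modules that carry a unimodular form, $\kappa$ is an explicit infinite product, and $\theta(P,r) \in \Z[1/2]$ is given by a finite count of matrices over $R$ (Definition \ref{mudef}). In particular $\delta(A/K)$ is an explicit linear combination of the sums $\sum_r(-1)^r\mu(r)$.
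\end{introthm}

For elliptic curves there are just six possibilities for a nonzero $R$ (Proposition \ref{six}). Suppose that $A = E$ is an elliptic curve with $E(K)[2] = 0$. Smith \cite[\S3.1]{sm2} showed that, given its parity, $s(\chi)$ follows the distribution of Poonen and Rains \cite{pr}, unless $E[2]$ has a Galois-equivariant automorphism $\zeta$ of order $3$ that commutes with the connecting maps coming from $E[4]$. In that case we call $E$ {\em exceptional}. The next theorem settles the exceptional case. The local invariant that matters is now an integer rather than a sign. Write $[q]_k := \prod_{i=1}^k(q^i-1)$.

\begin{introthm}
\label{thmb}
Suppose $E/K$ is exceptional. Fix a character $\chi_v$ at each place $v$ that divides $2\infty$ or where $E$ has bad reduction, let $W_v \subset H^1(K_v,E[2])$ be the Kummer image for $E^{\chi_v}$, and put $u := \frac12\sum_v \dim W_v/(W_v \cap \zeta W_v)$. Among the characters with these local components, those with $s(\chi) = r$ have density
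$$
\prod_{i \ge 1}(1+2^{1-2i})^{-1}
\sum_{\substack{j,k,l \ge 0\\ j+2k = r,\; j+2l = u}}
\frac{2^{k-2uk+2l^2-u^2}\,[4]_u}{[2]_j\,[4]_k\,[16]_l}.
$$
\end{introthm}

Without a principal polarization, the disparity itself takes a new form.

\begin{introthm}
\label{thmc}
Suppose $A/K$ is an abelian surface with a polarization $\lambda$ of degree $4$, and that $G_K$ acts on $A[2]$ through the full stabilizer of $\ker\lambda$ in $\GL(A[2])$. Then
$$
\delta(A/K) = c_0 + c_1\delta_0,
$$
where $\delta_0 \in [-1,1]$ is up to sign a finite product of local factors, and $c_0 \approx 0.010$ and $c_1 \approx 0.210$ are the absolute constants \eqref{cdef}.
\end{introthm}

The closest earlier work is that of Smith \cite{sm1,sm2}. He bounded the moments of $2^{s(\chi)-\tau(\chi)}$ for every $A$. Extending \cite{hb,sd,kane,kmr2}, he also found the distribution of $s(\chi)$ on the twists with $\tau(\chi)=0$ under genericity conditions on $A[4]$. Elliptic curves over $\Q$ that fail these conditions were treated by Smith \cite{sm3} and by Pan and Tian \cite{pt}. Bartel and Morgan \cite{bm1,bm2} treated certain principally polarized abelian varieties over $\Q$ with full rational $2$-torsion. When $u=0$, the distribution in Theorem \ref{thmb} is the unitary one that occurs in \cite{bm2}; see also Shu's model \cite{shu}.

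In one respect we obtain less than \cite{kmr}. There the characters are ordered by their largest ramified prime, and the formula for the disparity is exact from some point on. Our formulas are limits in the conductor ordering, and we cannot prove them in the ordering of \cite{kmr}.

Our starting point is Smith's description of the Selmer group by symbols between the primes ramified in $\chi$. We arrange the symbols into a matrix that is Hermitian over a group ring $\Lambda$, up to a fixed shift. Its diagonal contains the spins of \cite{fimr}, which we do not try to control. We show that changes of basis at totally split primes make them irrelevant, so that the matrix may be taken uniformly random. We then eliminate almost all the variables. What remains turns out to be uniformly random over the larger ring $R$, and this gives the formula with no moment problem to solve.

Sections \ref{symb}--\ref{equi} reduce the problem to one about random matrices over $\Lambda$. In \S\ref{lin} we isolate the part of $A[2]$ that contributes randomly, and in \S\ref{ring} we define $R$. Theorem \ref{thma} is proved in \S\ref{mass}, and Theorems \ref{thmb} and \ref{thmc} in \S\ref{ell} and \S\ref{surf}.

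\section{Notation}
\label{notation}

Let $M := A[2]$, $L := K(A[4])$, $G := \Gal(L/K)$ and $\Lambda := \F_2[G]$. Let $\e$ be the augmentation of $\Lambda$ and $*$ the involution with $g^* = g^{-1}$. On matrices $*$ is the conjugate transpose. Put $\Lambda_0 := \F_2 \oplus \{a+a^* : a \in \Lambda\}$, and let $\Herm_n(\Lambda)$ be the group of $n \times n$ matrices $H = H^*$ with diagonal entries in $\Lambda_0$. It is spanned by the matrices $u^*u$, for rows $u \in \Lambda^n$. We write $\one$ for a column of ones.

Fix a finite set $\Sigma$ of places of $K$, containing those above $2\infty$ and the primes of bad reduction, such that $\O_{F,\Sigma}$ is principal for every field $F$ between $K$ and $L$. Let $L'$ be the maximal elementary abelian $2$-extension of $L$ unramified outside $\Sigma$, and $\Gamma := \Gal(L'/K)$. A {\em type} is a conjugacy class $t$ of $\Gamma$, and $o$ is the trivial type. The type of a prime $\q \notin \Sigma$ is its Frobenius class. For each $t$ fix $\gamma_t \in t$, let $\sigma_t$ be its image in $G$, and let $F_t := L^{\sigma_t}$.

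For $\sigma \in G$ and a submodule $T \subset M$ define
\begin{gather*}
W_\sigma := \{(2y,(\sigma-1)y) : y \in A[4],\ 2y \in M^\sigma\} \subset M \times M,\\
\tau_T(\sigma) := \dim(W_\sigma \cap (T \times T)) - \dim T = \dim (A/T)[2]^\sigma - \dim M^\sigma.
\end{gather*}
The last equality follows by counting the $y$ with $2y \in T$ and $(\sigma-1)y \in T$. Note that $W_1 = M \times 0$.

A {\em system} on a finite $\Lambda$-module $N$ is a subspace $\W \subset N^n \times N^n$. For an $n\times n$ matrix $H$ and a submodule $T$ put
$$
\Sol(H) := \{x \in N^n : (x,Hx) \in \W\}, \quad \tau_\W(T) := \dim(\W \cap (T^n \times T^n)) - n\dim T.
$$
For $T \subset T'$, the image of $\W \cap (T'^n \times T'^n)$ is a system $\W(T'/T)$ on $T'/T$. The dual system on $N^\vee := \Hom(N,\F_2)$ is
$$
\W^\perp := \{(x',y') : \ld x',y\rd = \ld y',x\rd \text{ for all } (x,y) \in \W\}.
$$
Its solutions are the functionals that vanish on $\{y+Hx : (x,y) \in \W\}$.

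Legendre and Hilbert symbols take values in $\F_2$. A random element of a finite set is uniformly distributed, and the distance between two distributions is their total variation distance. Unless otherwise stated, implied constants and the constants $c > 0$ depend only on $A$, $K$ and the choices fixed along the way.

\section{Symbols and Selmer groups}
\label{symb}

Let $F_{t,\Sigma}$ be the product of the completions of $F_t$ above $\Sigma$. The maximal elementary abelian $2$-extension of $F_t$ unramified outside $\Sigma$ lies in $L'$, and its Galois group is $F_{t,\Sigma}^\times/\O_{F_t,\Sigma}^\times(F_{t,\Sigma}^\times)^2$. Fix $\varpi_t \in F_{t,\Sigma}^\times$ representing $\gamma_t$, with $\varpi_o = 1$.

If $\q$ has type $t$, fix a prime of $L'$ above $\q$ with Frobenius $\gamma_t$. The prime of $F_t$ below it has degree one over $\q$ and is inert in $L$. By class field theory it has a generator $\pi_\q \in \O_{F_t,\Sigma}$ that equals $\varpi_t$ in $F_{t,\Sigma}^\times$ up to squares. We fix one.

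\begin{defn}
Suppose $\q,\q'$ have types $t,t'$. The {\em symbol} $z(\q,\q') \in \F_2[\ld\sigma_t\rd\backslash G/\ld\sigma_{t'}\rd]$ is the element whose coefficient at $g$ is the Legendre symbol $(g\pi_{\q'}/\pi_\q)$ in the field $F_t\cdot gF_{t'}$. If $\q = \q'$, we take the coefficient of the trivial double coset to be $0$.
\end{defn}

The next lemma is a form of the reciprocity laws in \cite{fimr,sm1}.

\begin{lem}
\label{recip}
There are $\phi(t,t') \in \Lambda$ and $\eta_t \in \F_2$, zero whenever an argument is $o$, with the following property. Let $\q_1,\ldots,\q_n$ be distinct primes of types $t_1,\ldots,t_n$. Put $Z^0_{ij} := \phi(t_i,t_j) + \eta_{t_i}$ if $i<j$ and $t_i = t_j$, and $Z^0_{ij} := \phi(t_i,t_j)$ otherwise. Then $(z(\q_i,\q_j))$ is the image of a matrix in $Z^0 + \Herm_n(\Lambda)$.
\end{lem}

\begin{proof}
Let $\rho(t,t')$ have coefficient $\sum_{w \mid \Sigma}(g\varpi_{t'},\varpi_t)_w$ at $g$, the Hilbert symbols being taken in $F_t\cdot gF_{t'}$. Quadratic reciprocity gives $z(\q,\q') + z(\q',\q)^* = \rho(t,t')$, except at the trivial double coset when $\q = \q'$. Let $\eta_t$ be the coefficient of $\rho(t,t)$ at that double coset.

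Suppose $g$ lies in a nontrivial double coset of $\ld\sigma_t\rd$ that is its own inverse, say $g^{-1} = agb$ with $a,b \in \ld\sigma_t\rd$. Then $ga$ acts on $F := F_t\cdot gF_t$ as an involution exchanging $\pi_\q$ and $g\pi_\q$. Over its fixed field $F_0$ consider the binary form $\mathrm{Tr}_{F/F_0}(\pi_\q x^2)$. Outside $\Sigma$ it is unimodular except at the prime below $\pi_\q$, where it is $\ld\pi_\q,g\pi_\q\rd$ and has Hasse invariant $(g\pi_\q/\pi_\q)$. So this symbol is the sum of the Hasse invariants above $\Sigma$, and depends only on $t$. It vanishes for $t=o$, by the same argument applied to $\mathrm{Tr}(x^2)$.

Hence $z(\q,\q)$ depends only on $t$ modulo the image of $\Lambda_0$. Let $\phi(t,t)$ lift one such symbol, with $\phi(o,o) = 0$. Then $\phi(t,t)+\phi(t,t)^*+\eta_t$ lifts $\rho(t,t)$. Order the types, and for $t<t'$ let $\phi(t,t')$ lift $\rho(t,t')$ and let $\phi(t',t) := 0$. Then the difference between $(z(\q_i,\q_j))$ and the image of $Z^0$ lifts to $\Herm_n(\Lambda)$.
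\end{proof}

Each $\chi$ corresponds to the square class of $d\prod_i \mathrm{N}_{F_{t_i}/K}\pi_{\q_i}$, for a unique $d \in \O_{K,\Sigma}^\times/(\O_{K,\Sigma}^\times)^2$ and a unique squarefree ideal $Q = \q_1\cdots\q_n$ prime to $\Sigma$. Let $\bn = (n_t)$ count the $\q_i$ of each type. The components $\chi_v$ for $v \in \Sigma$ depend only on $d$ and $\bn \bmod 2$. Therefore so does the product $W_\Sigma \subset \prod_{v \in \Sigma}H^1(K_v,M)$ of the Kummer images for $A^\chi$.

For $\q$ of type $t$ and $x \in M^{\sigma_t}$ let
$$
b_\q(x) := \mathrm{Cor}_{F_t/K}((\pi_\q) \cup x) \in H^1(K,M).
$$
Its localization $\beta_t(x)$ at $\Sigma$ depends only on $t$ and $x$, and $\beta_o = 0$.

\begin{defn}
\label{zdef}
Given $d$ and $t_1,\ldots,t_n$, let $\nu$ be the column of symbols $(d/\q_i)$, which depend only on $d$ and $t_i$. Put
$$
\cZ := \{Z \in Z^0 + \Herm_n(\Lambda) : \e(Z)\one = \nu\}.
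$$
For $Z \in \cZ$ let $\Sel(Z)$ be the space of $(\xi,x) \in H^1(\Gamma,M) \times M^n$ such that
$$
(x_i,(Zx)_i + \xi(\gamma_{t_i})) \in W_{\sigma_{t_i}} \text{ for all $i$}, \qquad \loc_\Sigma\xi + \textstyle\sum_i\beta_{t_i}(x_i) \in W_\Sigma.
$$
\end{defn}

Since $0 \times (\sigma-1)M \subset W_\sigma \subset M^\sigma \times M$, this space depends only on the images of the $Z_{ij}$ in the double coset spaces. The set $\cZ$ is a coset of
$$
\cH := \{H \in \Herm_n(\Lambda) : \e(H)\one = 0\}.
$$
The group $\cH$ contains $u^*u$ for every row $u$ with $\e(u)\one = 0$. It is spanned by those with $u = e_i+ge_j$, where $g \in G$, the $e_i$ are the unit rows, and $i=j$ is allowed.

\begin{prop}
\label{selz}
There is a $Z_\chi \in \cZ$ that lifts $(z(\q_i,\q_j))$ up to a diagonal matrix over $\F_2$, and $\Sel_2(A^\chi/K) \cong \Sel(Z_\chi)$.
\end{prop}

\begin{proof}
At $\q = \q_i$, with $\sigma = \sigma_{t_i}$, write $[y]$ for the unramified class with value $y$ at Frobenius. Every local class is uniquely $\chi_\q \cup x + [y]$ with $x \in M^\sigma$ and $y \in M/(\sigma-1)M$. We call $x$ its {\em ramification}. Inertia acts on $A^\chi[2^\infty]$ by $-1$, so the Kummer image is the image of $A^\chi(K_\q)[2]$. The point $2y$ gives the cocycle $g \mapsto \chi(g)gy-y$. Hence the Kummer image consists of the classes $\chi_\q \cup x + [y]$ with $(x,y) \in W_\sigma$.

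A global class unramified outside $\Sigma$ and $Q$ is uniquely $\xi + \sum_j b_{\q_j}(x_j)$ with $\xi$ unramified outside $\Sigma$, and then $\xi \in H^1(\Gamma,M)$. Corestriction acts on unramified classes by the natural map of coinvariants. So the double coset formula gives
$$
\loc_{\q_i}b_{\q_j}(x) = [z(\q_i,\q_j)x] \quad (i \ne j), \qquad
\loc_{\q_i}b_{\q_i}(x) = (\pi_{\q_i}) \cup x + [z(\q_i,\q_i)x].
$$
Write $(\pi_{\q_i}) = \chi_{\q_i} + [a_i]$ with $a_i \in \F_2$, and let $Z_\chi$ be the lift from Lemma \ref{recip} plus $\mathrm{diag}(a_i)$. The Selmer conditions are then those of Definition \ref{zdef}. The same formulas for the trivial module $\F_2$, applied to $\chi = (d) + \sum_j b_{\q_j}(1)$, give $\e(Z_\chi)\one = \nu$.
\end{proof}

We next confine the effect of $\Sigma$ to boundedly many coordinates.

\begin{defn}
\label{coredef}
Let $\omega = (d,\bn_0)$, where every entry of $\bn_0$ is $1$ or $2$. Choose $Z_\omega$ in the set $\cZ$ for $d$ and $\bn_0$. Choose a matrix $\Theta$ over $\Lambda$, say with $w$ rows, whose rows generate the left module $\{u \in \Lambda^{|\bn_0|} : \e(u)\one = 0\}$. Let $\Omega$ be the space of $(\xi,x,y) \in H^1(\Gamma,M) \times M^{|\bn_0|} \times M^w$ satisfying the conditions of Definition \ref{zdef} with $Z_\omega x + \Theta^*y$ in place of $Zx$. Let $\W_\omega \subset M^w \times M^w$ be the image of the map $(\xi,x,y) \mapsto (\Theta x,y)$ on $\Omega$, and $e_\omega$ the dimension of its kernel.

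For each type $t$ define a system in $M^2 \times M^2$ by
$$
\W_t := \{(x,y) : (x_1,y_2) \in W_{\sigma_t},\ (x_2,y_1+\eta_tx_2) \in W_{\sigma_t}\},
$$
and put $\W^\bm := \prod_t \W_t^{m_t}$ for a vector $\bm$ of nonnegative integers.
\end{defn}

\begin{prop}
\label{normal}
Suppose $\bn = \bn_0+2\bm$. For random $Z \in \cZ$, the distribution of $\dim\Sel(Z)$ is that of $e_\omega + \dim\Sol(H)$ for the system $\W_\omega \times \W^\bm$ and random $H \in \Herm_{w+2|\bm|}(\Lambda)$.
\end{prop}

\begin{proof}
Under the dot product, $\F_2^3$ is the orthogonal sum of the line spanned by $\one$ and a hyperbolic plane. So $\F_2^{n_t}$ has a basis consisting of $n_{0,t}$ orthonormal vectors with sum $\one$ and $m_t$ hyperbolic pairs, orthogonal to them and to one another. Let $\Pi \in \GL_n(\F_2)$ have these bases as its columns, and replace $x$ by $\Pi^{-1}x$ and $Z$ by $\Pi^*Z\Pi$.

The space $W_\sigma \otimes \F_2^{n_t}$ is invariant under $\GL_{n_t}(\F_2)$, and $\xi$ and $\beta_t$ enter only through the vector $\one \in \F_2^{n_t}$. So on the orthonormal coordinates the conditions of Definition \ref{zdef} keep their form. On each hyperbolic pair they become $(x_1,(Zx)_2),\,(x_2,(Zx)_1) \in W_{\sigma_t}$.

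Let $Y$ be the $n_t \times n_t$ matrix with ones above the diagonal and zeros elsewhere. Then $Y+Y^* = 1+\one\one^*$. Hence in the new basis $Y$ is, modulo symmetric matrices, the sum of the analogous matrix of size $n_{0,t}$ and $m_t$ blocks $\mat0100$. It follows that $\cZ$ becomes the coset, through the direct sum of $Z_\omega$ and blocks $\mat0{\eta_t}00$, of the group
$$
(\Theta \oplus 1)^*\,\Herm_{w+2|\bm|}(\Lambda)\,(\Theta \oplus 1).
$$
The proposition now follows from Definition \ref{coredef}.
\end{proof}

\section{Changing basis at split primes}
\label{shear}

Fix $d$ and $t_1,\ldots,t_n$. Let $S$, $J_1$, $J_2$ be disjoint sets of indices whose union omits some index $j_0$, and suppose all indices in $J_1 \cup J_2$ have type $o$. Define $\cH \supset \cH_0 \supset \cH_1 \supset \cH_2$ by imposing in turn that the $S \times S$ block vanishes, that the rows in $S$ vanish, and that the diagonal entries lie in $\F_2$. Below, $J$ is one of $J_1$, $J_2$.

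\begin{lem}
\label{shearlem}
Suppose $U$ is a matrix supported in rows in $J$ and columns outside $J$, with $\e(U)\one = 0$. Then $Z \mapsto (1+U)^*Z(1+U)$ is a permutation of $\cZ$ that preserves $\dim\Sel(Z)$.
\end{lem}

\begin{proof}
We have $(1+U)^2 = 1$. The rows and columns of $Z^0$ in $J$ vanish, as do the entries of $\nu$ in $J$, so $\cZ$ is preserved. The map $x \mapsto (1+U)x$ changes only coordinates in $J$, which are unconstrained in Definition \ref{zdef} except through $Zx$. That definition requires $Zx$ to vanish on $J$, and $(1+U)^*$ fixes all vectors that vanish on $J$.
\end{proof}

\begin{prop}
\label{shearprop}
Suppose $Z \in \cZ$ and that the blocks $Z_{S,J} : \Lambda^J \to \Lambda^S$ are surjective for $J = J_1,J_2$. Then the distance between the distributions of $\dim\Sel$ on $Z+\cH_2$ and on $\cZ$ is $O(n^2\,2^{O(|S|)-\min(|J_1|,|J_2|)/2})$.
\end{prop}

\begin{proof}
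We first compare any coset $\mathcal{X} \subset \cZ$ of a group $\cH'$ with $\mathcal{X}+u^*u$ in two cases. In both, $\lambda$ runs over columns with entries in $\F_2$, supported in $J$, with at least two nonzero entries.
\begin{enumerate}
\item[(a)] $\cH' = \cH_2$ and $u = (1+g)e_i$ with $i \notin S \cup J$. Put $S' := S \cup \{i\}$, and use only those $\lambda$ killed by the $S \times J$ block, which is constant on both cosets.
\item[(b)] $\cH' = \cH_0$ and $u = e_i+ge_j$ with $i,j \notin J$. Put $S' := S$.
\end{enumerate}
Suppose $Y \in \mathcal{X}$ satisfies
\begin{equation}
\label{ev1}
(Y\lambda)_{S'} = 0, \qquad \lambda^*Y\lambda = 1.
\end{equation}
With $y := Y\lambda$, Lemma \ref{shearlem} for $U = \lambda u$ takes $Y$ to $Y' = Y+u^*u+(u^*y^*+yu)$. The term in parentheses lies in $\cH'$. So $Y' \in \mathcal{X}+u^*u$, and
\begin{equation}
\label{ev2}
(Y'\lambda)_{S'} = (u^*)_{S'}, \qquad \lambda^*Y'\lambda = 1.
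\end{equation}

Some index lies outside $S' \cup J$. Hence on either coset the following are independent and uniform: the entries $Y_{ab}$ for $a<b$ in $J$, the values $\e(Y_{aa})$ for $a \in J$, and the entries in the columns $J$ of row $i$ (in case (a)) or of the rows $S$ (in case (b)). Therefore the events \eqref{ev1} for different $\lambda$ are pairwise independent, so are the events \eqref{ev2}, and all have the same probability $p \gg |\Lambda|^{-|S|}$. In particular $Y \mapsto Y'$ is a bijection from \eqref{ev1} to \eqref{ev2}.

So the two cosets give the same distribution of $\dim\Sel$ if each matrix is weighted by the number of $\lambda$ satisfying \eqref{ev1} or \eqref{ev2}, respectively. If $k$ is the total number of $\lambda$, these weights have mean $pk$ and variance at most $pk$. Weighting therefore moves each distribution by at most $(pk)^{-1/2}$, and $k \ge 2^{|J|}|\Lambda|^{-|S|}-|J|-1$.

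Using $O(n^2)$ such comparisons, case (a) passes from $Z+\cH_2$ to $Z+\cH_1$, and case (b) passes from $Z+\cH_0$ to $\cZ$, within the stated error.

It remains to pass from $Z+\cH_1$ to $Z+\cH_0$. The cosets of $\cH_1$ are determined by their rows in $S$. Within $Z+\cH_0$, all but a proportion $2|\Lambda|^{|S|}2^{-\min|J_i|}$ of them satisfy the surjectivity hypothesis. We claim that all of these give the same distribution. If $U$ has zero columns in $S$, the map of Lemma \ref{shearlem} permutes the cosets of $\cH_1$ and adds $Z_{S,J}U$ to the rows in $S$. So we can add any matrix $\Delta$ with $\e(\Delta)\one = 0$ whose columns in $S \cup J$ vanish. To go from one coset to another, first use $J_1$ to correct the columns in $J_2$, compensating in column $j_0$. Then use $J_2$ to correct the remaining columns.
\end{proof}

\section{Equidistribution of symbols}
\label{equi}

\begin{thm}
\label{transfer}
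Fix $d$, and let $Q$ be a random squarefree ideal prime to $\Sigma$ with $\N Q \le X$. Given $Q$, let $Z$ be a random element of $\cZ$. Then the distance between the distributions of $(\bn,s(\chi))$ and $(\bn,\dim\Sel(Z))$ tends to $0$ as $X \to \infty$.
\end{thm}

We begin with a bilinear estimate, proved by the method of \cite[\S5]{fimr}.

\begin{lem}
\label{bilin}
There is a $\vartheta>0$ with the following property. Let $\psi$ be a nontrivial character of $\F_2[\ld\sigma_t\rd\backslash G/\ld\sigma_{t'}\rd]$, and let $x \ge y$. If $|a_\q|,|a'_{\q'}| \le 1$, then
$$
\sum_{\N\q \le x}\ \sum_{\N\q' \le y} a_\q a'_{\q'}\psi(z(\q,\q')) \ll xy^{1-\vartheta},
$$
where $\q \ne \q'$ run over primes of types $t$ and $t'$.
\end{lem}

\begin{proof}
The coefficient of $z(\q,\q')$ at $g$ is the Legendre symbol, modulo $\pi_\q$ in $F_t$, of the norm of $g\pi_{\q'}$ from $F_t\cdot gF_{t'}$. For distinct double cosets these norms generate distinct primes above $\q'$. So $\psi(z(\q,\q'))$ is the value at the prime $(\pi_\q)$ of a quadratic ray class character $\psi_{\q'}$ of $F_t$, ramified above $\q'$ and otherwise only above $\Sigma$. For $\q' \ne \q''$ the character $\psi_{\q'}\psi_{\q''}$ is nonprincipal. Counting ideals in ray classes gives
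$$
\sum_{\N\mathfrak{a} \le x^k}\psi_{\q'}\psi_{\q''}(\mathfrak{a}) \ll y^{O(1)}x^{k(1-c)} \le x^k/y
$$
for a large fixed $k$. By H\"older's inequality the $k$-th power of our sum is
$$
\ll y^{k-1}\sum_{\q'}\Bigl|\sum_{\N\mathfrak{a} \le x^k}a(\mathfrak{a})\psi_{\q'}(\mathfrak{a})\Bigr|
$$
with $|a(\mathfrak{a})| \le k!$. By Cauchy--Schwarz in $\mathfrak{a}$ this is $\ll y^{k-1}x^{k/2}(yx^k)^{1/2}$. Take $\vartheta = 1/2k$.
\end{proof}

Put $\ell := \log\log X$ and $y_0 := \exp(\ell^3)$. Fix an ordering of all primes compatible with the norm, and list $\q_1,\ldots,\q_n$ in increasing order. Let $S := \{i : \N\q_i \le y_0\}$. Let $J_1$ and $J_2$ consist of the indices of type $o$ for which $\log\log\N\q_i$ lies in $(\ell/4,\ell/2]$ and $(\ell/2,3\ell/4]$, respectively. By the Tur\'an--Kubilius inequality, with probability $1-o(1)$ we have
\begin{equation}
\label{typical}
|S|+|J_1|+|J_2| < n \le 2\ell, \qquad |S| \le \sqrt\ell, \qquad |J_1|,|J_2| \ge c\ell.
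\end{equation}

\begin{lem}
\label{onto}
With probability $1-o(1)$, the lift $Z_\chi$ can be chosen so that its $S \times J_1$ and $S \times J_2$ blocks are surjective.
\end{lem}

\begin{proof}
Assume \eqref{typical}, and let $J$ be $J_1$ or $J_2$. By Gasch\"utz's lemma, a generating tuple of length $|J| \ge |S|$ in a quotient of $\Lambda^S$ lifts to a generating tuple of $\Lambda^S$. So it suffices that the symbols map $\Lambda^J$ onto $\bigoplus_{i \in S}\F_2[\ld\sigma_{t_i}\rd\backslash G]$.

If they do not, some nonzero functional kills the image. Since $\varpi_o = 1$, reciprocity then gives a nonempty product $\alpha$ of distinct conjugates of the $\pi_{\q_i}$, $i \in S$, such that $\q_j$ splits completely in $L'(\sqrt\alpha)$ for all $j \in J$. Each $Q_S := \prod_{i \in S}\q_i$ gives at most $2^{|G|\sqrt\ell}$ such fields, and their discriminants are at most $\exp(\ell^4)$.

By \cite[Lemma 3]{stark}, the zeta function of a field of absolute discriminant $\Delta$ has at most one zero in $[1-1/(4\log\Delta),1)$. Apply this to composita. It follows that among all our extensions $L'(\sqrt\alpha)/L'$, for all $Q_S$, at most one has an $L$-function with a zero in $(1-\ell^{-5},1)$. Its discriminant tends to infinity with $X$. Its ramified primes outside $\Sigma$ must divide $Q$, so it occurs with probability $o(1)$.

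For each of the other fields, the effective Chebotarev theorem \cite{lo} shows that asymptotically half of the primes of $L'$ of norm up to $x$ are inert, uniformly for $\log\log x \ge \ell/4$. So $Q$ must avoid a set of primes, of norm $X^{o(1)}$, with $\sum 1/\N\q \gg \ell$. By the upper bound sieve, the number of multiples of $Q_S$ of norm at most $X$ that do so is $\ll e^{-c\ell}X/\N Q_S$. Since $\sum 1/\N Q_S \ll \ell^3$, the total over $\alpha$ and $Q_S$ is $o(X)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{transfer}]
Let $\mathcal{D}(Q)$ record the types $t_1,\ldots,t_n$, the sets $S,J_1,J_2$, and the symbols $z(\q_i,\q_j)$ for which $i=j$ or one of $i,j$ is in $S$. When $n \le 2\ell$ it takes $\exp(O(\ell^2))$ values.

The remaining symbols are determined by the $z(\q_j,\q_i)$ with $j>i$ outside $S$. Let $\psi$ be one of the $\exp(O(\ell^2))$ nontrivial characters of this family of symbols, nontrivial at the pair $(j,i)$, say. Sum $\psi$ over the $Q$ with a given value of $\mathcal{D}(Q)$, first fixing $Q' := Q/\q_i\q_j$. All other conditions and factors involve $\q_i$ and $\q_j$ separately, except that $\q_i$ precedes $\q_j$ and $\N(\q_i\q_j) \le X/\N Q'$.

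Cut each dyadic range of norms into about $y_0^{\vartheta/3}$ equal intervals. Bound trivially the boxes that meet the boundary of these two conditions, and apply Lemma \ref{bilin} to the others. This bounds the sum by $O(y_0^{-\vartheta/3}(\log X)^2X/\N Q')$. The total over $Q'$, $\psi$ and $\mathcal{D}$ is $o(X)$, because $y_0 = \exp(\ell^3)$.

So up to distance $o(1)$, the remaining symbols are uniform and independent given $\mathcal{D}(Q)$. This means that the symbols are distributed as the image of a random element of $Z_\chi+\cH_2$. Now apply Proposition \ref{shearprop}, using \eqref{typical} and Lemma \ref{onto}.
\end{proof}

\section{Random linear systems}
\label{lin}

\begin{lem}
\label{first}
Let $\W \subset N^n \times N^n$ be any system, $T \subset N$ a submodule, and $H \in \Herm_n(\Lambda)$ random.
\begin{enumerate}
\item We always have $\dim(\Sol(H) \cap T^n) \ge \tau_\W(T)$.
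\item The expected number of $x \in \Sol(H)$ whose coordinates generate $T$ is at most $|T|^{\dim T}2^{\tau_\W(T)}$.
\item The expected size of $\Sol(H)$ is $\ll \max_T 2^{\tau_\W(T)} \le \min_{H'}|\Sol(H')|$, with implied constant depending only on $|N|$.
\end{enumerate}
\end{lem}

\begin{proof}
Counting equations gives (i). If the coordinates of $x$ generate $T$, then at most $\dim T$ of them already do. The coordinates of $Hx \in T^n$ at all other indices are then independent and uniform in $T$. Summing over $(x,y) \in \W \cap (T^n \times T^n)$ gives (ii), and (iii) follows.
\end{proof}

\begin{defn}
\label{chamber}
For a submodule $T \subset M$ let $\tau_T$ also denote the linear form $\tau_T(\bm) := \sum_t m_t\tau_T(\sigma_t)$. For each of the distinct forms that arise, consider the subset of the open positive orthant on which it is larger than all the others. The nonempty ones are open convex cones, which we call {\em chambers}. For a chamber $C$ let $\tau_C$ be the corresponding form. For $\bm \in C$ let $D = D(\bm)$ be the distance from $\bm$ to the boundary of $C$.

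We have $\tau_{T+T'}+\tau_{T \cap T'} \ge \tau_T+\tau_{T'}$ on the orthant. So among the $T$ with $\tau_T = \tau_C$ there is a smallest one $T_0$ and a largest one $T_1$. Put $N := T_1/T_0$.
\end{defn}

This is a Harder--Narasimhan construction; compare \cite{king} and the favored twists of \cite{sm2}. From now on we fix $\omega$ and $C$. Note that $\tau_{\W^\bm}(T) = 2\tau_T(\bm)$, and that $\tau_T(\bm) \le \tau_C(\bm)-cD$ unless $\tau_T = \tau_C$. We write $\Sol_N$ for the solutions of the system induced on $N$.

\begin{prop}
\label{reduce}
For $\W = \W_\omega \times \W^\bm$ and random $H$, with probability $1-O(2^{-cD})$ we have
$\dim\Sol(H) = \tau_\W(T_0)+\dim\Sol_N(H)$.
\end{prop}

\begin{proof}
If there is a solution outside $T_1^n$, then by Lemma \ref{first}(i) there are at least $2^{\tau_\W(T_1)}$ of them. By Lemma \ref{first}(ii) this has probability $O(2^{-cD})$.

In the system dual to $\W(T_0)$, the annihilator of a submodule $T \subsetneq T_0$ has $\tau$-value $\tau_\W(T)-\tau_\W(T_0) \le O(1)-cD$. So with probability $1-O(2^{-cD})$ this dual system has no nonzero solution. In that case $(x,y) \mapsto y+Hx$ maps $\W(T_0)$ onto $T_0^n$. Now apply the snake lemma to this map on $0 \to \W(T_0) \to \W(T_1) \to \W(N) \to 0$.
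\end{proof}

Since $\tau_{T_0} = \tau_{T_1}$, the system $\W^\bm(N) \subset N^n \times N^n$ has dimension $n\dim N$ for every $\bm$, where $n = 2|\bm|$. Call $H \in \Herm_n(\Lambda)$ {\em regular for $\bm$} if this system has no nonzero solution.

\begin{prop}
\label{regular}
If $\bm \in C$ and $D(\bm)$ is sufficiently large, there is a regular matrix for $\bm$.
\end{prop}

\begin{proof}
Let $k := \F_{2^f}$, and extend scalars to $k$ in $N$ and in $\W' := \prod_t W_{\sigma_t}(N)^{m_t}$. The $k[G]$-submodules $T \subset N_k$ give linear forms $\tau_T$ from a finite set independent of $f$. At a point of $C$, the largest $T$ maximizing $\tau_T$ is stable under $\Gal(k/\F_2)$, so the maximum is $0$. Hence either $\tau_T = 0$ or $\tau_T(\bm) \le -cD$. Take a maximal chain $0 = N_0 \subset \cdots \subset N_r = N_k$ of submodules with $\tau_{N_j} = 0$.

Let $Y$ be a random $|\bm| \times |\bm|$ matrix over $k[G]$, with no symmetry imposed. A nonzero $x$ with $(x,Yx) \in \W'$ gives a nonzero solution on some $N_j/N_{j-1}$. The expected number of solutions there that generate $T/N_{j-1}$ is at most $|k|^{\tau_T(\bm)}$, because all coordinates of $Yx$ are uniform. These solutions are permuted freely by $k^\times$. There are at most $|k|^{(\dim N)^2}$ submodules $T$, and $\tau_T \ne 0$ if $N_{j-1} \subsetneq T \subsetneq N_j$. So for $D$ larger than a constant $D_0$, a nonzero $x$ exists with probability at most $2r/(|k|-1)$.

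Let $\eta$ be the diagonal matrix of the $\eta_t$. For $f \ge f_0$, a constant, there is thus a $Y$ such that neither $Y$ nor $Y^*+\eta$ has a nonzero solution. Restrict scalars to $\F_2$, using a basis of $k$ that is orthonormal for the trace form so that $*$ is preserved. Then $\mat0{Y^*}Y0$ is regular for $f\bm$.

Finally, every $\bm$ with $D(\bm)$ large can be written as $f_0\bm'+(f_0+1)\bm''$ with $D(\bm'),D(\bm'') > D_0$: take $\bm'' \equiv \bm \pmod{f_0}$ from a fixed finite set. Direct sums of regular matrices are regular.
\end{proof}

\section{The ring $R$}
\label{ring}

Let $\Nt := N \oplus N^\vee$, and extend each system $\W$ on $N$ to the system $\W \oplus \W^\perp$ on $\Nt$. The ring $\End(N) \times \End(N^\vee)$ has the involution that transposes and exchanges the two factors, and the natural map from $\Lambda$ respects the involutions.

\begin{defn}
Suppose $H$ is regular for some $\bm$, not necessarily in $C$. For every $z \in \Nt^n$ there is a unique $x$ such that $(x,Hx+z)$ lies in the system $\W^\bm$ on $\Nt$. Write $x = \cE z$. We call $\cE$ the {\em resolvent} of $H$. It is a matrix over $\End(N) \times \End(N^\vee)$, and $\cE^* = \cE$ by the definition of the dual system. Define
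$$
R := \{u\cE v^*\}, \qquad R_0 := \{u\cE u^*\},
$$
where $\cE$ runs over all resolvents and $u,v$ over rows with entries in $\Lambda$.
\end{defn}

\begin{lem}
\label{ringlem}
The set $R$ is a $*$-stable ring containing the image of $\Lambda$. The set $R_0$ is an additive group containing $1$, and containing $a+a^*$ and $a^*R_0a$ for every $a \in R$.
\end{lem}

\begin{proof}
Direct sums show that both sets are groups, and replacing $u$ by $u+v$ shows that $a+a^* \in R_0$. The identity matrix is regular for the system $\W_o$, with resolvent $1$.

Given regular $H_1,H_2$ and rows $v,u$, consider the matrix
$$
\begin{pmatrix}H_1&v^*u&v^*u\\u^*v&H_2&0\\u^*v&0&H_2\end{pmatrix}.
$$
Its equations are $x_1 = \cE_1(z_1+v^*u(x_2+x_3))$ and $x_i = \cE_2(z_i+u^*vx_1)$ for $i = 2,3$. They imply $x_2+x_3 = \cE_2(z_2+z_3)$, so the matrix is regular. Its resolvent has $(1,2)$ block $\cE_1v^*u\cE_2$ and $(2,2)$ block $\cE_2+\cE_2u^*(v\cE_1v^*)u\cE_2$. These give the two multiplicative properties.
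\end{proof}

Taking a direct sum, fix $\bb$ and a regular $H_\bb$ whose resolvent $\cE_\bb$ alone yields every element of $R$ and of $R_0$. The next lemma describes $R$ directly in terms of $A[4]$, by a condition like that defining the cofavored submodules of \cite{sm2}.

\begin{lem}
\label{neutral}
A $\Lambda$-submodule $T \subset \Nt^k$ is an $R$-submodule if and only if $\tau_T(\sigma) = 0$ for all $\sigma$, where $\tau_T(\sigma)$ is computed with the system induced by $W_\sigma$. In particular, $R$ is the smallest such submodule of $\End(\Nt) \cong \Nt^{\dim\Nt}$ containing $1$.
\end{lem}

\begin{proof}
If $H$ is regular for $\bm$, the injection $(x,y) \mapsto y+Hx$ from $\W^\bm(T)$ to $T^n$ is onto exactly when $\tau_T(\bm) = 0$. It is also onto exactly when $\cE T^n \subset T^n$. By Proposition \ref{regular}, a linear form that vanishes at all such $\bm$ is zero.
\end{proof}

For a finitely generated projective right $R$-module $P$, let $\Herm(P)$ be the group of sesquilinear forms spanned by the forms $(p,p') \mapsto u(p)^*a\,u(p')$ with $u \in \Hom_R(P,R)$ and $a \in R_0$. By a {\em form} we mean an element of this group. Thus $\Herm(R^n)$ consists of the matrices $H = H^*$ with diagonal in $R_0$, and it contains all resolvents of size $n$. A form on $P \oplus P'$ consists of a form on each summand and an arbitrary pairing between them. Pullbacks of forms are forms. Hence so are inverses $H^{-1} = (H^{-1})^*HH^{-1}$ of unimodular forms, and Schur complements.

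If $H_0$ is regular for $\bm$ with resolvent $\cE_0$, then the solutions for any other matrix $H$ are identified with the kernel of the form
\begin{equation}
\label{double}
\mathbf{A} := \begin{pmatrix}H+H_0&1\\1&\cE_0\end{pmatrix} \in \Herm(R^{2n}).
\end{equation}

\begin{rem}
If $H$ is also regular, its resolvent is the upper left block of $\mathbf{A}^{-1}$. When $\bm \in C$, Proposition \ref{regular} shows that every regular matrix is a direct summand of one for a multiple of $\bm$. So the pair $(R,R_0)$ is generated, under the operations of Lemma \ref{ringlem}, by $\Lambda$ and the entries of the single matrix $\cE_0$. In particular it can be found by a finite computation.
\end{rem}

Let $\rad$ be the radical of $R$, and write $\bar P := P/P\rad$. The ring $\bar R$ is a product of $*$-stable factors, each simple or the product of two simple rings exchanged by $*$. The image of $R_0$ decomposes accordingly. If $*$ is nontrivial on the center of a factor, every symmetric element is of the form $a+a^*$. Otherwise the symmetric elements modulo those of this form make up a simple module under $b \mapsto a^*ba$, leaving two possibilities for the image of $R_0$. By Morita theory each factor is therefore of one of four kinds.
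$$
\renewcommand{\arraystretch}{1.2}
\begin{array}{|l|l|c|}
\hline
\text{kind} & \text{forms} & \text{constant} \\
\hline\hline
\text{split} & \text{pairings of two $\F_q$-spaces} & \prod_{j \ge 1}(1-q^{-j}) \\
\hline
\text{unitary} & \text{Hermitian forms over $\F_{q^2}$} & \prod_{j \ge 1}(1+q^{1-2j})^{-1} \\
\hline
\text{symmetric} & \text{symmetric forms over $\F_q$} & \prod_{j \ge 1}(1-q^{1-2j}) \\
\hline
\text{alternating} & \text{alternating forms over $\F_q$} & \prod_{j \ge 1}(1-q^{1-2j}) \\
\hline
\end{array}
$$
Call $P$ {\em admissible} if it carries a unimodular form. This means that the two dimensions agree at each split factor, and that the dimension is even at each alternating factor. The constant in the table is the classical limit, as the admissible dimension grows, of the probability that a random form is nondegenerate (see \cite{fg}).

\begin{defn}
\label{mudef}
Let $\kappa$ be the product of the constants of the factors of $\bar R$. For $H \in \Herm(R^w \oplus P)$ put
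$$
\Sol_N(H) := \{(x,z) \in N^w \oplus (P \otimes_R N) : H(x,z) = (y,0) \text{ with } (x,y) \in \W_\omega(N)\}.
$$
Let $\theta(P,r)$ be the proportion of $H \in \Herm(R^w \oplus P)$ such that $H(P,P) \subset \rad$ and $\dim\Sol_N(H) = r$. Define
$$
\mu_{\omega,C}(r) := \kappa\sum_P\frac{|\End_R(P)|}{|\Aut_R(P)|}\,\theta(P,r),
$$
summing over the isomorphism classes of admissible $P$. If $N = 0$, this is the unit mass at $0$.
\end{defn}

\section{The mass formula}
\label{mass}

We first treat matrices that are random over $R$.

\begin{prop}
\label{overR}
Consider the system $\W_\omega \times \W^{j\bb} \times \W_o^k$ on $N$, and a random form $H$ over $R$ of the corresponding size. As $k \to \infty$ the distribution of $\dim\Sol_N(H)$ tends to $\mu_{\omega,C}$, uniformly in $j$.
\end{prop}

\begin{proof}
After translating $H$ by $H_\bb^{\oplus j}$, the middle condition reads $x = \cE y$ with $\cE := \cE_\bb^{\oplus j}$. Split $\cE$ orthogonally as $\cE' \oplus \cE''$, where $\cE'$ is unimodular and $\cE''$ has values in $\rad$. Translating $H$ by $\cE'^{-1}$ turns the first part of the condition into $y = 0$.

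Let $H''$ be the block of $H$ belonging to the second part. The form $\mat{H''}11{\cE''}$ is unimodular, so the variables of the second part can be eliminated. This translates the remaining block of $H$ by a form independent of that block. We are left with the space $\Sol_N(H)$ of Definition \ref{mudef} for a random $H \in \Herm(R^w \oplus P')$, where $P'$ is admissible and has $R^{2k}$ as a summand.

Condition on the reduction of $H$ to $\bar P'$. Choose $P' = P \oplus P_1$ so that $\bar P$ is the kernel of this reduction. Then $H$ is unimodular on $P_1$, so $P$ is admissible. Eliminating $P_1$ leaves a form on $R^w \oplus P$ that is random subject to $H(P,P) \subset \rad$.

It remains to find the distribution of $P$. The number of copies of $\bar P$ in $\bar P'$ is at most, and asymptotic to, $|\Hom(\bar P,\bar P')|/|\Aut(\bar P)|$. Each of them is the kernel with probability
$$
(\kappa+o(1))\,|\Herm(\bar P)|^{-1}\,|\Hom(\bar P,\bar P_1)|^{-1}.
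$$
So $P$ occurs with limiting probability
$$
\frac{\kappa\,|\End(\bar P)|}{|\Aut(\bar P)|\,|\Herm(\bar P)|} = \frac{\kappa\,|\End(P)|}{|\Aut(P)|\,|\Herm(\bar P)|}.
$$
These limits are summable, and bound the probabilities up to the factor $\kappa^{-1}$. Since $|\Herm(\bar P)|^{-1}$ is the probability that a random form has $H(P,P) \subset \rad$, the proposition follows by dominated convergence.
\end{proof}

The next two lemmas produce randomness over $R$ from randomness over $\Lambda$. Call a matrix {\em full} if it is regular and its resolvent has $\cE_\bb$ as a diagonal block.

\begin{lem}
\label{fourier}
Fix $k$. Let $\bm \in C$ and $n = 2|\bm|$. Outside a subset of $\Herm_n(\Lambda)$ of probability $O(2^{-cD})$, every $H$ that is full for $\bm$ has the following property: if $U$ is a random $k \times n$ matrix over $\Lambda$, then the distribution of $U\cE U^*$ is within $O_k(2^{-cD})$ of uniform on $\Herm(R^k)$.
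\end{lem}

\begin{proof}
Let $\varphi$ be a nonzero functional on $R$. For regular $H$, let $\rho(H)$ be the rank of the $\F_2$-bilinear form $\varphi(u\cE v^*)$ on $\Lambda^n$. Write $\varphi(r) = \sum_{l=1}^{l_0}\ld\alpha_l,ra_l\rd$ with $a_l \in \Nt$ and $\alpha_l \in \Nt^\vee$. For arbitrary $H$, consider the tuples $(v^*,x_1,\ldots,x_{l_0})$ satisfying
$$
(x_l,Hx_l+v^*a_l) \in \W^\bm(\Nt) \text{ for all $l$}, \qquad \textstyle\sum_l\ld\alpha_l,ux_l\rd = 0 \text{ for all $u \in \Lambda^n$}.
$$
They are the solutions of a system on $\Lambda \oplus \Nt^{l_0}$ that does not depend on $H$. For regular $H$ they form a space of dimension $n|G|-\rho(H)$.

By Proposition \ref{regular}, for large $D$ there is a regular matrix $H' \oplus H_\bb^{\oplus j}$ for $\bm$ with $j \gg D$. It has $\rho \ge j$, by the choice of $H_\bb$. Lemma \ref{first}(iii) and Markov's inequality now show that, outside a set of probability $O(2^{-j/2})$, every regular $H$ has $\rho(H) \ge j/2$. Discard these sets for all $\varphi$.

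A nonzero functional on $\Herm(R^k)$ gives a quadratic form
$$
\sum_a\varphi_a(u_a\cE u_a^*) + \sum_{a<b}\varphi_{ab}(u_a\cE u_b^*)
$$
in the rows $u_a$ of $U$, where the $\varphi_a$ and $\varphi_{ab}$ are functionals on $R_0$ and $R$. Suppose that some $\varphi_{ab}$, or some functional $r \mapsto \varphi_a(r+r^*)$, is nonzero. Then the associated bilinear form has rank at least $j/2$, so the corresponding character has mean at most $2^{-j/4}$ in absolute value. Otherwise the quadratic form is additive. It is nonzero because $H$ is full, so the mean is $0$. Fourier inversion completes the proof.
\end{proof}

\begin{lem}
\label{border}
For every $h$ there are $j$ and $c_h>0$ with the following property. Suppose $\bm$ has a regular matrix, and $H$ is a matrix with $\dim\Sol_N(H) \le h$ for $\W^\bm$. Then a random extension of $H$ to a matrix for $\bm+j\bb$ is full with probability at least $c_h$.
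\end{lem}

\begin{proof}
We first construct one full extension. Let $\mathcal{K} \subset \bar R^{2n}$ be the kernel of the reduction of the form $\mathbf{A}$ in \eqref{double}. Every simple $R$-module is a subquotient of $\Nt$, and the corank of a square matrix cannot grow on passing to a submodule or a quotient. So $\mathcal{K}$ has length $O(h)$. It injects into the first $n$ coordinates, and hence into $O(h)$ of them. So there is a projection $\bar R^{2n} \to \mathcal{K}$ that depends only on those coordinates.

Both $\bar R^{2n}$ and $\bar R^{2n}/\mathcal{K}$ are admissible, so $\mathcal{K}$ is too. Pull back a unimodular form on $\mathcal{K}$ along the projection, and lift it to $\Xi \in \Herm(R^n)$ supported on the same coordinates. Adding $\Xi$ to $H$ makes $\mathbf{A}$ unimodular.

By the choice of $\cE_\bb$, we can write $\Xi = \sum_iU_i\cE_\bb U_i^*$ with $O(h^2)$ matrices $U_i$ over $\Lambda$. Extend $H$ by $j$ diagonal blocks $H_\bb$, joining the first ones to $H$ by the $U_i$ and the others, including the last, by $0$. Eliminating the new variables replaces $H$ by $H+\Xi$. So this extension is regular, and the last diagonal block of its resolvent is $\cE_\bb$.

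Now regard $(x,y) \mapsto y+H^+x$, for an arbitrary extension $H^+$, as a square matrix over $\F_2$. The new entries occur linearly, and only in $O(j)$ rows and columns. So the determinant and the cofactors are polynomials of degree $O(j)$ in the new entries. Hence the event that $H^+$ is regular with last resolvent block $\cE_\bb$ has an indicator function of degree $\Delta = O_j(1)$. This function is not identically zero. A nonzero Boolean function of degree at most $\Delta$ is nonzero with probability at least $2^{-\Delta}$.
\end{proof}

\begin{thm}
\label{limit}
For the system $\W_\omega \times \W^\bm$ and a random $H$ over $\Lambda$, the distribution of $\dim\Sol_N(H)$ tends to $\mu_{\omega,C}$ as $D(\bm) \to \infty$.
\end{thm}

\begin{proof}
Fix large integers $h$, $I$ and $k$, and let $j$ be given by Lemma \ref{border}. For large $D$ we can write $\W^\bm = \W^{\bm_0} \times \W^{Ij\bb} \times \W_o^k$, with $\bm_0 \in C$ and $D(\bm_0) \to \infty$. For $0 \le i \le I$ let $H_i$ be the diagonal block of $H$ belonging to $\W^{\bm_0} \times \W^{ij\bb}$.

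By Lemma \ref{first}(iii), each $\Sol_N(H_i)$ has bounded expected size. So with probability $1-O(2^{-h})$ at least half of the $H_i$ with $i<I$ have $\dim\Sol_N(H_i) \le h$. Each time this happens, $H_{i+1}$ is full with conditional probability at least $c_h$. Thus some $H_i$ is full, except with probability $O(2^{-h})+(1-c_h)^{I/2}$.

Condition on the first such $i$ and on $H_i$. Except with probability $o(1)$, this $H_i$ satisfies the conclusion of Lemma \ref{fourier}. Write $H = \mat{H_i}{U^*}U{H'}$. The blocks $U$ and $H'$ are still random and independent, and the size of $H'$ is bounded as $D \to \infty$. Eliminating the variables of $H_i$ leaves the system $\W_\omega \times \W^{(I-i)j\bb} \times \W_o^k$ with the matrix $H'+U\cE U^*$, where $\cE$ is the resolvent of $H_i$. Up to distance $o(1)$ this is a random form over $R$, so Proposition \ref{overR} applies. Now let $D$, $I$, $h$ and $k$ tend to infinity, in that order.
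\end{proof}

Say that $\chi$ is in the {\em class} $(\omega,C)$, where $\omega = (d,\bn_0)$, if its unit is $d$, $\bn \equiv \bn_0 \pmod2$, and $\bn \in C$. On this class $\tau(\chi) = \tau_C(\bn) \equiv \tau_C(\bn_0) \pmod2$. Put
$$
e_{\omega,C} := e_\omega+\tau_{\W_\omega}(T_0)-\tau_C(\bn_0).
$$
Let $f_\omega$ be the norm of the $\Sigma$-part of the conductor of $\chi$, and $p_\omega := f_\omega^{-1}/\sum_{\omega'}f_{\omega'}^{-1}$. Let $\mathbf{a}$ be the vector with entries $a_t := |t|/|\Gamma|$, and let $\mathbf{g}$ have independent centered Gaussian entries of variances $a_t$. Let $p_C$ be the probability that $\mathbf{a}+x\mathbf{g} \in C$ for all small $x>0$.

\begin{thm}
\label{main}
The class $(\omega,C)$ has density $p_\omega p_C$, and these densities sum to $1$. The characters in this class with $s(\chi) = \tau(\chi)+e_{\omega,C}+r$ have density $p_\omega p_C\,\mu_{\omega,C}(r)$. In particular
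$$
\delta(A/K) = \sum_{\omega,C}(-1)^{e_{\omega,C}+\tau_C(\bn_0)}\,p_\omega p_C\sum_{r \ge 0}(-1)^r\mu_{\omega,C}(r).
$$
\end{thm}

\begin{proof}
Suppose $|z_t| = 1$ for all $t$. By Artin induction, $\sum_Q\prod_tz_t^{n_t}\N Q^{-s}$ is a product of complex powers of Hecke $L$-functions and an Euler product that converges absolutely for $\mathrm{Re}(s)>1/2$. The Selberg--Delange method \cite[Chapter II.5]{ten} shows that the mean of $\prod_tz_t^{n_t}$ over $\N Q \le X$ is
$$
(F(z)+o(1))(\log X)^{\sum_ta_tz_t-1}
$$
uniformly in $z$, with $F$ continuous and $F(1,\ldots,1) = 1$.

Take $z_t = \pm\exp(ix_t/\sqrt\ell)$. We find that $(\bn-\ell\mathbf{a})/\sqrt\ell$ converges in distribution to $\mathbf{g}$, and that $\bn \bmod 2$ becomes uniform and independent of it. So with probability $1-o(1)$ the vector $\bn$ lies in a chamber, at a distance from the boundary tending to infinity, and the chamber is $C$ with limiting probability $p_C$.

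The conductor of $\chi$ has norm $f_\omega\N Q$, and the number of $Q$ with $\N Q \le X$ is asymptotically proportional to $X$. This gives the first assertion. For the second, combine Theorem \ref{transfer} (with $X/f_\omega$ for $X$), Propositions \ref{normal} and \ref{reduce}, and Theorem \ref{limit}. Each $\mu_{\omega,C}$ has total mass $1$ by Proposition \ref{overR}, so the formula for $\delta(A/K)$ follows.
\end{proof}

This proves Theorem \ref{thma}.

\section{Example: elliptic curves}
\label{ell}

We use the global metabolic structures of \cite[Definition 3.3]{kmr}. Such a structure on a two-dimensional module $V$ consists of quadratic forms on the spaces $H^1(K_v,V)$ that induce the Tate pairings, admit Lagrangian subspaces, vanish on unramified classes outside $\Sigma$, and sum to zero on global classes. Give $V^n \times V^n$ the quadratic form $\ld x,y\rd = \sum_i\ld x_i,y_i\rd$ coming from the alternating pairing on $V$.

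\begin{lem}
\label{lagr}
Suppose $V$ has a global metabolic structure. Let $\mathcal{V}$ be the product of the $H^1(K_v,V)$ for $v$ in $\Sigma \cup \{\q_1,\ldots,\q_n\}$, and let $\mathcal{K} \subset \mathcal{V}$ be Lagrangian. Let $\cL$ be the set of $(x,y) \in V^n \times V^n$ for which some global class $\xi$, unramified at all other places, has ramification $x$ and satisfies $\loc\,\xi+[y] \in \mathcal{K}$. Then $\cL$ is Lagrangian.
\end{lem}

\begin{proof}
The image $\mathcal{G} \subset \mathcal{V}$ of these global classes is Lagrangian, by Poitou--Tate duality. Let $\Delta \subset \mathcal{V} \oplus \mathcal{V}$ be the isotropic subspace of pairs $(\xi,\xi)$ with $\xi$ unramified at every $\q_i$. Then $\Delta^\perp$ consists of the pairs $(\xi,\xi+[y])$, and
$$
\Delta^\perp/\Delta \cong \prod_iV^{\sigma_{t_i}} \times \prod_iV/(\sigma_{t_i}-1)V
$$
with the form $\ld x,y\rd$. By \cite[Lemma 2.2]{kmr} the image of $(\mathcal{G} \oplus \mathcal{K}) \cap \Delta^\perp$ in this space is Lagrangian, and $\cL$ is its preimage in $V^n \times V^n$.
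\end{proof}

Now let $A = E$ be an elliptic curve. Since $\tau_M = 0$, in each chamber either $N = 0$ or $N = M$. If $N = 0$, then $s(\chi) = \tau(\chi)+e_{\omega,C}$ for almost all $\chi$ in the class.

\begin{prop}
\label{six}
Suppose $N = M$. Then $\W_\omega$ is Lagrangian, $R$ is a subring of $\End(M)$ with the adjugate involution, $R_0 = \F_2$, and the admissible modules are the free ones. The ring $\bar R$ has a single factor, whose kind is as follows.
$$
\begin{array}{|l|l|}
\hline
R & \text{kind} \\
\hline\hline
\End(M) & \text{alternating} \\
\hline
\text{triangular matrices, or } \F_2 \times \F_2 & \text{split} \\
\hline
\F_4 & \text{unitary} \\
\hline
\F_2[x]/(x^2), \text{ or } \F_2 & \text{symmetric} \\
\hline
\end{array}
$$
\end{prop}

\begin{proof}
By \cite[Lemmas 5.2 and 5.4]{kmr}, $M$ has a global metabolic structure for which the Kummer images of all twists are Lagrangian. The system $\W_\omega \times \W^\bm$ is obtained from the resulting $\cL$ of Lemma \ref{lagr} in three steps: a shift $y \mapsto y+Hx$ with $H \in \cH$, the change of basis $\Pi$, and the replacement of $\cL$ by $\{(\Theta x,y) : (x,\Theta^*y) \in \cL\}$. Each step preserves Lagrangians, the first because $\ld x,u^*ux\rd = 0$ and the last by \cite[Lemma 2.2]{kmr}.

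So $\W_\omega$ and the $\W_t$ are Lagrangian. Hence the Weil pairing identifies the systems on $M$ and $M^\vee$, and every resolvent satisfies $\ld\cE z,z\rd = 0$. The only $a \in \End(M)$ with $\ld ax,x\rd = 0$ for all $x$ are $0$ and $1$. The rest follows from the list of subrings of $\End(M)$.
\end{proof}

The distributions found over $\Q$ in \cite{sm3,pt} belong to the first two rows of the table.

\begin{proof}[Proof of Theorem \ref{thmb}]
Here $M$ is irreducible, so $N = M$ and $\tau(\chi) = 0$. That $\zeta$ commutes with the connecting maps means that it preserves every $W_\sigma$. Lemma \ref{neutral}, applied to the graph of $\zeta$, shows that $R$ commutes with $\zeta$. So $R = \F_4$. Identify $M$ with $\F_4$. Then $\ld x,y\rd$ is the value of a Hermitian form $\beta$ on $\F_4^w \times \F_4^w$.

We first determine $\W_\omega$. Let $\Omega'$ be defined like $\Omega$ but with no condition at $\Sigma$. It is an $\F_4$-space. Since $M^G = 0$, the matrix $\Theta$ is injective on $M^{|\bn_0|}$, and so $\Theta^*$ is surjective. A class $\xi$ with $\xi(\gamma_t) \in (\sigma_t-1)M$ for all $t$ lies in $H^1(K(M)/K,M) = 0$. Hence $\Omega'$ embeds in $M^w \times M^w$, so that $e_{\omega,C} = 0$. By Poitou--Tate duality, the same vanishing shows that $\Omega'$ maps onto $\prod_{v \in \Sigma}H^1(K_v,M)$.

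Now $\W_\omega$ is the preimage of $W_\Sigma$, and the Kummer images at odd primes of good reduction are stable under $\zeta$. So $W_0 := \W_\omega/(\W_\omega \cap \zeta\W_\omega)$ has dimension $2u$. As $\W_\omega$ is Lagrangian, the orthogonal complement of $\W_\omega \cap \zeta\W_\omega$ is $\W_\omega+\zeta\W_\omega$. The quotient of the latter by the former is $W_0 \otimes \F_4$, and $\beta$ restricts to a nondegenerate alternating $\F_2$-valued form on $W_0$.

In Definition \ref{mudef} take $P = \F_4^{k+i}$ and $H = \mat{H_0}{U^*}U0$, with $U$ of rank $i$. Then $\cL := \{(x,H_0x+U^*z) : Ux = 0\}$ is a Lagrangian $\F_4$-subspace, and
$$
\dim_{\F_2}\Sol_N(H) = 2k+\dim_{\F_2}(\cL \cap \W_\omega).
$$
Giving $\cL$ is the same as giving $\ker U$ and the restriction of $H_0$ to it. So the pair $(k,\cL)$ has mass
\begin{equation}
\label{umass}
\frac{\kappa\,2^{(k+i)^2}}{|\GL_{k+i}(\F_4)|}\cdot
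\frac{|\GL_{k+i}(\F_4)|}{|\GL_k(\F_4)|\,4^{ki+(k+i)w}}\cdot2^{-(w-i)^2}
= \frac{\kappa\,2^{k-2wk-w^2}}{[4]_k}.
\end{equation}
This does not depend on $\cL$. Hence $\mu_{\omega,C}$ depends only on the orbit of $\W_\omega$ under the unitary group. By Witt's theorem we may take $\W_\omega = W_0 \times (0 \times \F_4)^{w-u}$. Coordinates with the system $0 \times \F_4$ can be deleted, so we may assume that $w = u$ and $\W_\omega = W_0$.

It remains to count the $\cL \subset W_0 \otimes \F_4$ with $\dim(\cL \cap W_0) = j$. If $j = 0$, then $\cL = \{\zeta a+\iota a : a \in W_0\}$ for some $\iota \in \End(W_0)$. This is a Lagrangian $\F_4$-subspace exactly when $\iota^2+\iota+1 = 0$ and $\beta(a,\iota a) = 0$ for all $a$. Equivalently, $\iota$ makes $W_0$ a symplectic $\F_4$-space with trace form $\beta$. There are $|\Sp_{2u}(\F_2)|/|\Sp_u(\F_4)|$ such $\iota$ if $u$ is even, and none otherwise.

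In general $\cL \cap W_0$ is one of $[4]_u/([4]_{u-j}[2]_j)$ isotropic subspaces, and we apply this count to its orthogonal complement modulo itself. So $u-j = 2l$ is even, and the number of $\cL$ is $2^{2l^2}[4]_u/([2]_j[16]_l)$. Multiplying by \eqref{umass} proves the theorem.
\end{proof}

\section{Example: surfaces with a polarization of type $(1,2)$}
\label{surf}

Let $A$ and $\lambda$ be as in Theorem \ref{thmc}, and let $\lambda'$ be the polarization of $A^\vee$ with $\lambda'\lambda = 2$. Put $V_1 := \ker\lambda$ and $V_2 := \ker\lambda' \cong M/V_1$. Let $a(\chi)$ and $b(\chi)$ be the dimensions of the Selmer groups of the twists of $\lambda$ and $\lambda'$. Here the Galois action is large enough that we can evaluate the distribution directly from Theorem \ref{transfer}.

\begin{lem}
Each $V_i$ has a global metabolic structure for which the Kummer images of all twists are Lagrangian.
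\end{lem}

\begin{proof}
By symmetry take $i = 1$. Mumford's function $e_*$ \cite[\S2]{mum} identifies the symmetric line bundles over $\bar K$ that induce $\lambda$ with the quadratic refinements of the pairing $e_2(x,\lambda y)$ on $M$. Exactly one of these comes from the anisotropic form on $M/V_1$, so the corresponding bundle is defined over $K$. Its theta group gives quadratic forms on the $H^1(K_v,V_1)$, with sum zero on global classes, for which the Kummer images are Lagrangian \cite[\S4]{pr}.

These forms are $\F_2$-valued. Indeed the pairing on $V_1$ has an invariant quadratic refinement, so the Tate pairings are alternating \cite{pr2}. Finally, $-1$ acts on the theta group through the restriction of $e_*$ to $V_1$ \cite[\S2]{mum}, which is trivial. So twisting does not change the theta group or the forms.
\end{proof}

\begin{lem}
\label{parities}
The mean $\delta_0$ of $(-1)^{a(\chi)+b(\chi)}$ is up to sign a finite product of local factors. Given the parity of $a(\chi)+b(\chi)$, that of $a(\chi)$ is equidistributed.
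\end{lem}

\begin{proof}
By \cite[Theorem 3.9]{kmr}, $a(\chi)-a(1)$ is congruent modulo $2$ to $\sum_v\dim W_v/(W_v \cap W_v^\chi)$, where $W_v$ and $W_v^\chi$ are the Kummer images in $H^1(K_v,V_1)$. At $\q \mid Q$ with Frobenius $\sigma$, the intersection is the kernel of $V_1/(\sigma-1)V_1 \to M/(\sigma-1)M$. So the term at $\q$ is $\dim M^\sigma-\dim V_2^\sigma$. For $b(\chi)$ it is $\dim M^\sigma-\dim V_1^\sigma$.

Modulo $2$ the sum of these two terms is a character of $G$, namely the sum of the sign characters of the two groups $\GL(V_i)$. By reciprocity, $(-1)^{a(\chi)+b(\chi)}$ is therefore a constant sign times a product of functions of the $\chi_v$, $v \in \Sigma$. The formula for $p_\omega$ and weak approximation show that these components are independent. This proves the first assertion.

Choose a type $t$ in the commutator subgroup of $\Gamma$ that acts on $M$ as a transvection trivial on $V_1$ and $V_2$. A prime of type $t$ has a generator that is a square at every place of $\Sigma$. So increasing $n_t$ by $1$ and multiplying $d$ by a suitable fixed unit preserves the $\chi_v$ for $v \in \Sigma$, and hence $p_\omega$. It changes the parity of $a(\chi)$, since $\dim M^{\sigma_t}-\dim V_2^{\sigma_t} = 1$.
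\end{proof}

Put $p(a) := (2^a/[2]_a)\prod_{j \ge 0}(1+2^{-j})^{-1}$. Then $2p(a)$ is the limiting probability that a large random alternating matrix over $\F_2$, of size congruent to $a$ modulo $2$, has corank $a$. Let $m(a,b)$ be the mean of $(-1)^{\mathrm{rank}}$ over the $a \times b$ matrices over $\F_2$, and define
\begin{equation}
\label{cdef}
c_0 := \sum_{a,b \ge 0}(-1)^{a+b}p(a)p(b)m(a,b), \qquad c_1 := \sum_{a,b \ge 0}p(a)p(b)m(a,b).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thmc}]
Fix a $\chi$ with all $n_t$ large, and let $H \in \cH$ be random. Write $x(\xi)$ for the ramification of a class $\xi$ at $\q_1,\ldots,\q_n$. For $V = V_1$, $M$ or $V_2$, let $\Sel_H(V)$ be the group of global classes $\xi$ such that $\loc\,\xi+[Hx(\xi)]$ satisfies all the Kummer conditions for the twist by $\chi$. Thus $\Sel_H(M) \cong \Sel(Z_\chi+H)$.

The map $\xi \mapsto x(\xi)$ is injective on $\Sel_H(V_i)$. Indeed, a class in its kernel is unramified outside $\Sigma$ and vanishes at every $\gamma_t$ that acts trivially on $M$. So it lies in $H^1(K(M)/K,V_i)$. This group is zero by inflation-restriction, since $V_i$ is not a quotient of $\Hom(V_2,V_1)$ and $H^1(\GL(V_1) \times \GL(V_2),V_i) = 0$.

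Let $\cL_i \subset V_i^n \times V_i^n$ be given by Lemma \ref{lagr}, and let $X_i$ be its projection to the first factor. The space $X_i$ contains all vectors supported on indices of type $o$, so it is large. The group $\Sel_H(V_i)$ is the kernel of the alternating form $(x,x') \mapsto \ld x',y+Hx\rd$ on $X_i$, where $(x,y) \in \cL_i$.

Split $M = V_1 \oplus V_2$ as a vector space. Choose $g_i \in G$ acting with order $3$ on $V_i$ and trivially on the other summand. Then $\iota_i := g_i+g_i^{-1}$ acts as the projection to $V_i$, and $\iota_i^* = \iota_i$ and $\e(\iota_i) = 0$. If $Y$ has entries in $\iota_i\Lambda$, then $Y+Y^* \in \cH$. Such matrices give every alternating form on $V_i^n$, and the zero form on the other space. So the two forms above are independent and uniform. Their coranks $a$ and $b$ have the parities of $a(\chi)$ and $b(\chi)$, as we see by taking $H = 0$.

Our local conditions on $V_1$ and $V_2$ are the preimage and the image of those on $M$, and those on $V_1$ are self-dual. By Morgan and Smith \cite[\S\S1.2 and 3]{ms}, the image of $\Sel_H(M)$ in $\Sel_H(V_2)$ is therefore the left kernel of the Cassels--Tate pairing $\Sel_H(V_2) \times \Sel_H(V_1) \to \F_2$. As $V_2^G = 0$, the dimension of $\Sel_H(M)$ is $a+b$ minus the rank of this pairing.

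Now add $Y+Y^*$ to $H$, where the entries of $Y$ are of the form $\iota_1(g-1)\iota_2$ with $g$ trivial on $V_1$ and $M/V_1$. Then $Y$ induces an arbitrary map $V_2^n \to V_1^n$, and $Y^*$ kills $M^n$. The groups $\Sel_H(V_i)$ do not change. The local lifts of $\xi \in \Sel_H(V_2)$ used to define the pairing change by $[Yx(\xi)]$, so its value at $(\xi,\xi')$ changes by $\ld Yx(\xi),x(\xi')\rd$. Hence, given the two Selmer groups, the pairing is uniformly distributed.

By Theorem \ref{transfer} and Lemma \ref{parities}, $s(\chi)$ is thus distributed as $a+b$ minus the rank of a random $a \times b$ matrix, where $(a,b)$ has probability $(1+(-1)^{a+b}\delta_0)p(a)p(b)$. Taking the mean of $(-1)^{s(\chi)}$ gives $c_0+c_1\delta_0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bm1} A. Bartel, A. Morgan, Hasse principle in twist families and distributions of $2$-Selmer groups, arXiv:2508.14026.

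\bibitem{bm2} A. Bartel, A. Morgan, On $2$-Selmer distributions for abelian varieties with extra endomorphisms, with an appendix by S. Frengley, arXiv:2612.02246.

\bibitem{fimr} J. Friedlander, H. Iwaniec, B. Mazur, K. Rubin, The spin of prime ideals, {\em Invent. Math.} {\bf 193} (2013).

\bibitem{fg} J. Fulman, L. Goldstein, Stein's method and the rank distribution of random matrices over finite fields, {\em Ann. Probab.} {\bf 43} (2015).

\bibitem{hb} D. R. Heath-Brown, The size of Selmer groups for the congruent number problem II, {\em Invent. Math.} {\bf 118} (1994).

\bibitem{kane} D. Kane, On the ranks of the $2$-Selmer groups of twists of a given elliptic curve, {\em Algebra Number Theory} {\bf 7} (2013).

\bibitem{king} A. King, Moduli of representations of finite-dimensional algebras, {\em Quart. J. Math.} {\bf 45} (1994).

\bibitem{klo} Z. Klagsbrun, R. Lemke Oliver, The distribution of $2$-Selmer ranks of quadratic twists of elliptic curves with partial two-torsion, {\em Mathematika} {\bf 62} (2016).

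\bibitem{kmr} Z. Klagsbrun, B. Mazur, K. Rubin, Disparity in Selmer ranks of quadratic twists of elliptic curves, {\em Ann. of Math.} {\bf 178} (2013).

\bibitem{kmr2} Z. Klagsbrun, B. Mazur, K. Rubin, A Markov model for Selmer ranks in families of twists, {\em Compos. Math.} {\bf 150} (2014).

\bibitem{lo} J. Lagarias, A. Odlyzko, Effective versions of the Chebotarev density theorem, in: {\em Algebraic number fields}, Academic Press (1977).

\bibitem{morgan} A. Morgan, Quadratic twists of abelian varieties and disparity in Selmer ranks, {\em Algebra Number Theory} {\bf 13} (2019).

\bibitem{ms} A. Morgan, A. Smith, The Cassels--Tate pairing for finite Galois modules, arXiv:2103.08530.

\bibitem{mum} D. Mumford, On the equations defining abelian varieties I, {\em Invent. Math.} {\bf 1} (1966).

\bibitem{pt} J. Pan, Y. Tian, On the distribution of $2$-Selmer ranks of quadratic twists of elliptic curves over $\Q$, arXiv:2503.21462.

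\bibitem{pr} B. Poonen, E. Rains, Random maximal isotropic subspaces and Selmer groups, {\em J. Amer. Math. Soc.} {\bf 25} (2012).

\bibitem{pr2} B. Poonen, E. Rains, Self cup products and the theta characteristic torsor, {\em Math. Res. Lett.} {\bf 18} (2011).

\bibitem{shu} J. Shu, Quadratic spaces and Selmer groups of abelian varieties with multiplication, arXiv:2504.21272.

\bibitem{sm1} A. Smith, The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families I, arXiv:2207.05674.

\bibitem{sm2} A. Smith, The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families II, arXiv:2207.05143.

\bibitem{sm3} A. Smith, The Birch and Swinnerton-Dyer conjecture implies Goldfeld's conjecture, arXiv:2503.17619.

\bibitem{stark} H. Stark, Some effective cases of the Brauer--Siegel theorem, {\em Invent. Math.} {\bf 23} (1974).

\bibitem{sd} P. Swinnerton-Dyer, The effect of twisting on the $2$-Selmer group, {\em Math. Proc. Cambridge Philos. Soc.} {\bf 145} (2008).

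\bibitem{ten} G. Tenenbaum, {\em Introduction to analytic and probabilistic number theory}, third edition, Amer. Math. Soc. (2015).

\bibitem{yu} M. Yu, Selmer ranks of twists of hyperelliptic curves and superelliptic curves, {\em J. Number Theory} {\bf 160} (2016).

\end{thebibliography}

\end{document}
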